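# Hamilton decompositions and the number of Hamilton cycles of the middle levels graph and the odd graph

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The *middle levels graph* $M_n$ has as vertices the $n$-subsets and $(n+1)$-subsets of $[2n+1]$, joined by inclusion. The *odd graph* $O_n$ has as vertices the $n$-subsets, joined when disjoint. Both graphs are regular of degree $d=n+1$ and have $N=\Theta(4^n/\sqrt n)$ vertices.

**Previous results.** Mütze and Weber [11] constructed $2^{\binom n2}$ different 2-factors of $M_n$. Building on this, Mütze [9] proved that $M_n$ has at least $\frac14 2^{2^{\lfloor (n+1)/4\rfloor}}$ Hamilton cycles; see [5] for a shorter proof. Mütze, Nummenpalo and Walczak [10] proved that $O_n$ is Hamiltonian for $n\ge3$, with at least $2^{2^{n-6}}$ Hamilton cycles for $n\ge 6$. These are the best lower bounds I know, and their logarithms are at most $N^{1/2+o(1)}$.

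The conjecture that odd graphs decompose into Hamilton cycles goes back to Meredith and Lloyd [8] and Biggs [1]. To my knowledge, not even two edge-disjoint Hamilton cycles were known in $M_n$ or $O_n$ for all large $n$. Bradač and Janzer [2] recently found many edge-disjoint Hamilton cycles in the Kneser graph $K(2n+t,n)$ when $t$ exceeds a large constant. Their method needs degree at least a large power of $\log N$, whereas here $d=\Theta(\log N)$.

**New results.**

**Theorem 1.** *For all sufficiently large $n$, each of $M_n$ and $O_n$ is the edge-disjoint union of $\lfloor (n+1)/2\rfloor$ Hamilton cycles and, if $n$ is even, one perfect matching.*

**Theorem 2.** *Let $G$ be $M_n$ or $O_n$, and let $N=|V(G)|$. The number of Hamilton cycles of $G$ is*
$$\big((1+o(1))\,n/e\big)^{N}.$$
*The same estimate holds for the number of 2-factors.*

The order of $O_n$ is odd exactly when $n+1$ is a power of two. So Theorem 1 also shows that, for large $n$, the chromatic index of $O_n$ is $n+1$ if and only if $n+1$ is not a power of two. The proofs are probabilistic, and I do not compute a threshold for $n$.

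**Outline.** We divide the desired cycles into batches. Each batch has a small reserved set of vertices, which each of its cycles covers by paths containing switching hexagons. All remaining edges are then decomposed exactly into paths that end in the reserved sets. This gives a 2-factorization in which every cycle meets a switch. Finally, each switch merges two cycles of one factor without changing the cycle structure of any other factor.

Merging cycles along hexagons comes from [5, 9]. Completing path covers in reserved sets is in the spirit of [4], and random layering is standard (see [2]). We also use the Kadison–Singer theorem of [7].

## 2. Preliminaries

Throughout, $G\in\{M_n,O_n\}$, $n$ is large, and $r=\lfloor d/2\rfloor$. The graph $G$ has girth 6. The symbols $\tilde O$ and $\tilde\Omega$ hide fixed powers of $\log d$, and all estimates are uniform.

### Slots and flows

Give each vertex $v$ an *out-slot* $v^+$ and an *in-slot* $v^-$. For a vertex set $C$, write $C^+$, $C^-$ and $C^\pm=C^+\cup C^-$ for its sets of slots. The bipartite graph $\widehat G$ on the slots has an edge $u^+v^-$, identified with the arc $u\to v$, whenever $uv\in E(G)$. Each component of $\widehat G$ is a copy of $M_n$.

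For an edge function $z$, put $\partial z(s)=\sum_{e\ni s}z(e)$. For $R\subseteq\widehat G$ and a function $b$ supported on $V(R)$, define
$$\|b\|_R=\inf\{\|z\|_\infty : z\text{ is supported on }E(R),\ \partial z=b\},\qquad \|b\|=\|b\|_{\widehat G}.$$
Let $b\langle C\rangle$ be the sum of $b$ over the out-slots of $C$ minus its sum over the in-slots of $C$. The max-flow min-cut theorem gives, with $0/0=0$,
$$\|b\|_R=\max_{C\subseteq V(R)}\frac{|b\langle C\rangle|}{e_R(C,V(R)\setminus C)}.\tag{1}$$

Call $b$ *balanced* if $b\langle C\rangle=0$ for each component $C$ of $\widehat G$. Every function $\partial z$ is balanced. The second eigenvalue of $M_n$ is $d-1$, so at least $|C|/2$ edges leave any set $C$ of at most half its vertices. Hence
$$\|b\|_\infty/d\le\|b\|\le2\|b\|_\infty\quad\text{for balanced }b.\tag{2}$$
Call $b$ *negligible* if $\|b\|=\tilde O(d^{-1/3})$. This implies $\|b\|_\infty=\tilde O(d^{2/3})$.

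We use *integrality* of flows: if $0\le z\le1$ and $\partial z$ is integer-valued, then some subgraph of the support of $z$ has degree function $\partial z$.

### Detours

Let $x,y\in V(M_n)$ have distance $k\in[1,8]$. Take a geodesic $x=v_0,\dots,v_k=y$ and a transposition $\sigma=(i\ i')$ with $i\in x\cap y$ and $i'\notin x\cup y$. The corresponding *detour* is the path
$$x,\ x',\ \sigma v_0,\dots,\sigma v_k,\ y',\ y$$
of length $k+4$. Here $x'$ is the unique common neighbour of $x$ and $\sigma x$, and likewise for $y'$.

There are $\Theta(d^2)$ detours from $x$ to $y$. Each edge, and each vertex other than $x$ and $y$, lies on $O(d)$ of them. For $k=1$, the $n^2$ middle edges of the detours are pairwise disjoint. We call them *opposite* to $xy$; this relation is symmetric.

Complementing the $(n+1)$-sets gives a covering map $M_n\to O_n$, which is an isomorphism on balls of bounded radius. This defines detours in $O_n$. Detours in $\widehat G$ are the lifts of those in $G$.

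### Zigzags

For even $L$ and $k\in\mathbb Z_L$, the *$k$-th zigzag* is the ordering
$$k,\ k+1,\ k-1,\ k+2,\ k-2,\dots,k+L/2$$
of $\mathbb Z_L$, as in Walecki's construction. Every ordered pair of distinct residues is consecutive in exactly one zigzag.

### The local lemma

Consider at most $Nd^{O(1)}$ events in a product probability space. Call the family *rare* if each event has probability $d^{-\omega(1)}$ and depends on $d^{O(1)}$ variables, and each variable affects $d^{O(1)}$ events. By the Lovász local lemma, with probability $e^{-o(N)}>0$ none of the events occurs.

Below, "we may assume" means that the failure events form a rare family. All such events for one random experiment are avoided simultaneously.

We need one other form. Suppose each event $\mathcal E$ depends on $|\mathcal E|$ variables, and for every variable $\zeta$,
$$\sum_{\mathcal E\text{ depending on }\zeta}2^{|\mathcal E|}\Pr(\mathcal E)\le\tfrac12.\tag{3}$$
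Then all the events can be avoided. This is the asymmetric local lemma with weights $2^{|\mathcal E|}\Pr(\mathcal E)$.

## 3. Flows in rich graphs

Call $R\subseteq\widehat G$ *rich* if:

* its minimum degree $\delta(R)$ is $\tilde\Omega(d)$;
* every slot of $\widehat G$ has $\tilde\Omega(d)$ $\widehat G$-neighbours in $V(R)$;
* any two slots of $R$ at distance 1 or 3 in $\widehat G$ are joined by $\tilde\Omega(d^2)$ detours in $R$.

Call $Z$ a *core* of $H\subseteq \widehat G$ if $H[Z]$ is rich and every vertex of $H$ has $\tilde\Omega(d)$ $H$-neighbours in $Z$. If edges are retained independently with probabilities $\tilde\Omega(1)$, then by McDiarmid's inequality we may assume that rich graphs stay rich and cores stay cores.

Let $R$ be rich. For each slot $s$, let $\nu_s$ be the uniform distribution on some $\tilde\Omega(d)$ neighbours of $s$ in $V(R)$. For $s\in V(R)$ we always take the set $N_R(s)$.

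For an edge $e=ss'$ of $\widehat G$, choose $w\sim\nu_s$ and $w'\sim\nu_{s'}$ independently, and then a uniformly random detour from $w$ to $w'$ in $R$. Give its edges the signs $+1,-1,\dots,+1$. Let $\theta_e$ be the expectation of this edge function. Then
$$\partial\theta_e=\nu_s+\nu_{s'},\qquad \sum_f|\theta_e(f)|\le7.$$

**Lemma 1.** *We have $|\theta_e(f)|=\tilde O(d^{-2})$ for all $e,f$. Moreover, $\|b\|_R=\tilde O(\|b\|)$ for every $b$ supported on $V(R)$.*

*Proof.* Each choice of $(w,w',\text{detour})$ has probability $\tilde O(d^{-4})$. Call it *degenerate* if $w=s'$ or $w'=s$.

For fixed $e$ and $f$, only $O(d^2)$ choices use $f$. Indeed, there are $O(d)$ degenerate pairs $(w,w')$, each with $O(d)$ detours through $f$. In a nondegenerate choice, up to $O(1)$ possibilities, $f$ determines either both transposed elements, or one of them and one of $w,w'$. This proves the first claim.

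When $e$ also varies, edge-transitivity shows that $f$ is used by $O(d^4)$ choices, of which $O(d^3)$ are degenerate. So $\sum_e|\theta_e(f)|=\tilde O(1)$.

Put $\Pi b=\sum_s b(s)\nu_s$. If $b=\partial z$, then $\Pi b=\partial\sum_e z(e)\theta_e$, so $\|\Pi b\|_R=\tilde O(\|b\|)$. Also
$$b+\Pi b=\partial z_b,\quad\text{where } z_b(ss')=\frac{b(s)}{\deg_R s}+\frac{b(s')}{\deg_R s'}\ \text{ for }ss'\in E(R).\tag{4}$$
Since $\|b\|_\infty\le d\|b\|$, the second claim follows. ∎

**Lemma 2.** *Let $R$ be rich. Let $b$ be a random balanced function on $V(R)$ with $\|b\|_\infty\le d^2$, determined by independent variables. Suppose that each value of $b$ depends on at most $d^3$ variables, each variable affects at most $d^3$ values, and $\mathbb E b(s)=0$ for all but at most $d^3$ slots. Then we may assume*
$$\|b\|_R\le100\|b\|_\infty/\delta(R)+d^{-2}.$$
*In particular, $b$ is then negligible whenever $\|b\|_\infty=\tilde O(d^{2/3})$.*

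*Proof.* The operator $\Pi$ does not increase $\max_s|b(s)|/\deg_R s$. Applying (4) fifty times with alternating signs gives $\|b-\Pi^{50}b\|_R\le100\|b\|_\infty/\delta(R)$.

Fix $s$ and write $\Pi^{50}b(s)=\sum_{s'}p(s')b(s')$. Two vertices of the $(2n+1)$-cube are joined by $O(d^{25})$ walks of length 50, so $p(s')=\tilde O(d^{-25})$. By reversibility, $\sum p(s')=\tilde O(1)$.

Thus $\Pi^{50}b(s)$ has mean $\tilde O(d^{-20})$. Each variable changes it by $\tilde O(d^{-20})$, and these bounds can be taken to sum to $\tilde O(d^5)$. By McDiarmid's inequality we may assume $\|\Pi^{50}b\|_\infty\le d^{-3}$. Since $\Pi^{50}b$ is balanced, (2) and Lemma 1 give $\|\Pi^{50}b\|_R\le d^{-2}$. ∎

The next lemma uses the following case of [7, Corollary 1.5]. If $\sum u_iu_i^T=I$ and $\|u_i\|^2\le\varepsilon$ for all $i$, then the indices split into two sets, over each of which the sum has norm at most $(1/\sqrt2+\sqrt\varepsilon)^2$. Iterating this to sparsify graphs is a known application.

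**Lemma 3.** *Let $R$ be rich and let $p\le10^{-5}\delta(R)$ be a power of two. Then $R$ decomposes into $p$ spanning subgraphs, each containing between $1/(2p)$ and $2/p$ of the edges of every cut of $R$.*

*Proof.* For $e=ss'\in E(R)$ put $b=1_{\{s,s'\}}$. Then $z_b-\theta_e$ is a unit flow between $s$ and $s'$, with energy at most $8/\delta(R)+\tilde O(d^{-2})$. So every edge has effective resistance at most $9/\delta(R)$.

We halve $R$ repeatedly. Suppose a part $H$ obtained after $i$ steps has Laplacian $\mathcal L_H\succeq 2^{-i-1}\mathcal L_R$. Its effective resistances are at most $\varepsilon_i=9\cdot2^{i+1}/\delta(R)$. Apply the quoted theorem to the signed incidence vectors of its edges, multiplied by $\mathcal L_H^{-1/2}$ on the image of $\mathcal L_H$. This splits $H$ into two graphs whose Laplacians lie between $\frac12(1\pm5\sqrt{\varepsilon_i})\mathcal L_H$.

Since $\sum_{i<\log_2p}5\sqrt{\varepsilon_i}<1/2$, the accumulated error factors stay in $[1/2,2]$. This maintains the hypothesis and proves the lemma. ∎

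We call these parts *sparsifiers*. By (1), each sparsifier $H$ satisfies
$$\|b\|_H\le2p\|b\|_R,\qquad\|\deg_H\|_R\le2/p.\tag{5}$$

## 4. Orienting and splitting

**Lemma 4.** *After deleting a perfect matching if $d$ is odd, $G$ has an orientation $\Gamma$ with all in- and out-degrees equal to $r$ and the following property. For any $x,y$ at distance $k\in[1,8]$ and any prescribed directions for the $k+4$ edges of a detour, $\Omega(d^2)$ detours from $x$ to $y$ have these directions in $\Gamma$.*

*Proof.* For odd $d$ we use a modular matching, following [3]. For an edge $AB$ of $O_n$ missing the element $a$, put
$$\chi(A,B)=\sum_{i\in A}i+|\{i\in B:i<a\}|\pmod d.$$
For fixed $A$ this takes every value once, and $\chi(A,B)+\chi(B,A)\equiv-1$. Hence the edges with $\chi=n/2$ form a perfect matching, which lifts to $M_n$.

Transposing $i\in A$ with $i'\in B$ changes $\chi$ by $i'-i+\epsilon$, where $|\epsilon|\le1$. So only $O(d)$ detours from $x$ to $y$ have a matching edge on their shifted geodesic. The same bound holds for their first two and last two edges, because each vertex meets one matching edge. Delete this matching.

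Independently, make each remaining edge directed one way, directed the other way, or *free*, each with probability $1/3$. By McDiarmid's inequality, we may assume that the directed edges already give the required detours. We may also assume that the graph $F\subseteq\widehat G$ of both arcs of all free edges is rich.

Put $z=1$ on the chosen arcs and $z=-1$ on their reversals. By Hoeffding's inequality and Lemma 2, we may assume $\partial z$ is negligible. Lemma 1 gives $z'$ on $F$ with $\partial z'=-\partial z$ and $|z'|\le1$. Replacing $z'(u^+v^-)$ by $\frac12(z'(u^+v^-)-z'(v^+u^-))$ preserves both properties.

Now $(1+z+z')/2$ is a fractional Eulerian orientation. All degrees are even, so integrality of flows rounds it to an Eulerian orientation that agrees with the directed edges. ∎

We regard $\Gamma$ as an $r$-regular spanning subgraph of $\widehat G$.

**Lemma 5.** *Let $Z$ be a core of $H$, and let $B=\tilde O(1)$. For $j\in[B]$, let $Z\subseteq W_j\subseteq V(H)$, let $f_j$ be an integer function supported on $W_j$, and let $x_j\ge0$ be supported on $E(H[W_j])$. Suppose that:*

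* *$\sum_jx_j=1$ on $E(H)$ and $\sum_jf_j=\deg_H$;*
* *each $f_j-\partial x_j$ is negligible;*
* *$x_j=\tilde\Omega(1)$ on the edges of $H[W_j]$ that meet $Z$.*

*Then $H$ decomposes into graphs $H_j\subseteq\operatorname{supp}x_j$ on $W_j$ with degree functions $f_j$.*

*Suppose in addition that $Z_j\subseteq W_j\setminus Z$ is a core of a spanning subgraph of $H[W_j]$ on which $x_j=\tilde\Omega(1)$. Then we can make $Z_j$ a core of $H_j$, for all $j$.*

*Proof.* **Rounding.** Independently, give each edge either a colour $j\in[B]$ or a place in one of the reserves $R_1,\dots,R_{B-1}$. An edge of $R_j$ counts with weight $1/2$ for each of the colours $j$ and $j+1$.

Only edges of $H[Z]$ enter reserves, and they enter each with a sufficiently small probability that is still $\tilde\Omega(1)$. Choose the other probabilities so that the expected weight of colour $j$ is $x_j$.

Let $b_j$ be $f_j$ minus the weighted degree function of colour $j$, so $\sum b_j=0$. By Hoeffding's inequality and Lemma 2, we may assume that every $b_j$ is negligible. We may also assume that the reserves are rich on $Z$, that each $s\in W_j$ has $\tilde\Omega(d)$ edges of colour $j$ to $Z$, and that $Z_j$ is a core of colour $j$.

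**Correction outside $Z$.** For $s\notin Z$, the numbers $b_j(s)$ are integers of size $\tilde O(d^{2/3})$ with sum zero. Whenever $b_j(s)<0$, choose $|b_j(s)|$ random edges of colour $j$ from $s$ to $Z$. Recolour the chosen edges so that each colour $k$ with $b_k(s)>0$ gains $b_k(s)$ of them. Do this independently for different $s$.

Each edge is recoloured with probability $\tilde O(d^{-1/3})$, so the expected change in $b_j$ is negligible. We may assume that $\tilde O(d^{2/3})$ edges are recoloured at each slot. By Lemma 2, we may assume that the deviation from the expected change is negligible too. Now every $b_j$ is negligible and supported on $Z$.

**Correction inside $Z$.** Put $c_j=b_1+\dots+b_j$. The function $\frac12\deg_{R_j}+c_j$ is integer-valued, and $\|c_j\|_{R_j}\le1/2$ by Lemma 1. By integrality, $R_j$ has a subgraph with this degree function. Give that subgraph colour $j$ and the rest of $R_j$ colour $j+1$. The degree function of colour $j$ changes by $c_j-c_{j-1}=b_j$, as required.

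The corrections affect only edges meeting $Z$. Outside $H[Z]$ they affect $\tilde O(d^{2/3})$ edges per slot. So the sets $Z_j$ remain cores. ∎

**Lemma 6.** *Let $S,S',U$ be disjoint vertex sets. Let $H\subseteq\widehat G$ be $D$-regular on $S^+\cup S'^-\cup U^\pm$, with core $Z=S^+\cup S'^-$. Then $H$ decomposes into $D$ perfect matchings, none of which contains a directed cycle when viewed as a set of arcs.*

*Proof.* For $s\in U^\pm$ let $a(s)$ be its number of neighbours in $Z$. Choose $\beta=\tilde\Omega(1)$ with $a(s)\ge\beta D$ for all $s$, and an even integer $L\in[4/\beta,4/\beta+2]$. Write $D=\sum_{k\in\mathbb Z_L}D_k$ with integers satisfying $|D_k-D/L|\le1$.

Label the vertices of $U$ independently and uniformly from $\mathbb Z_L$, and fix a linear order on $U$. Define weights $x_k$ on the arcs of $H$ within $U$ as follows.

* An arc between distinct labels has weight 1 for the zigzag $k$ in which these labels are consecutive, in that order.
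* An arc within label $i$ has weight $2/L$ for every $k\equiv i\pmod2$ if it goes forward in the linear order. Otherwise it has weight $2/L$ for every $k\not\equiv i\pmod 2$.

The support of each $x_k$ is acyclic, and $\mathbb Ex_k=1/L$ on these arcs. Let $y_k(s)$ be their total $x_k$-weight at $s\in U^\pm$. By Hoeffding's inequality we may assume
$$y_k(s)\le(1/L+2/L^2)(1-\beta)D+d^{2/3}\le D_k-\beta D/(3L).$$
Put $x_k=(D_k-y_k(s))/a(s)$ on the edges from $s$ to $Z$, and $x_k=1/L$ inside $Z$. Then $\sum x_k=1$, and $x_k=\tilde\Omega(1)$ on all edges meeting $Z$.

Every edge has $\mathbb Ex_k=D_k/D+\tilde O(1/d)$, so $D_k1_{V(H)}-\partial\mathbb Ex_k$ is negligible. The function $\partial(x_k-\mathbb Ex_k)$ vanishes outside $Z$. At a slot of $Z$ it is a sum of at most $d$ terms of size $\tilde O(1)$, which are independent because $G$ has girth 6. By Hoeffding's inequality and Lemma 2, we may assume it is negligible.

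Lemma 5 now splits $H$ into $D_k$-regular graphs with no directed cycles. Apply König's edge-colouring theorem to each. ∎

## 5. Batches

Set
$$q=2\lceil\log^5d\rceil,\qquad m=q^2,\qquad K=m^{30},\qquad \ell=m(2+3K/2),$$
$$\tau=\frac1{2\ell}=\Theta(m^{-31}),\qquad\lambda=r\tau(1-1/m)^{q-1}\sim\frac{\tau d}2,\qquad\bar D=\frac r{qm}.$$

A *batch* is a pair $j=(g,i)\in[q]\times\mathbb Z_m$. Its *group* is $g$, and $j+1$ means $(g,i+1)$. Choose integers $D_j$ with $|D_j-\bar D|\le1$ and $\sum D_j=r$. Batch $j$ will produce $D_j$ Hamilton cycles.

We shall choose a set of vertices called the *hub*. For each group, we partition the other vertices into $\ell$ equal *classes*. Each batch $j$ of the group owns classes $S_j$, $T_j$ and $Y_{j,a}$ $(a\in\mathbb Z_K)$, and $K/2$ further classes whose union is its *pool* $P_j$.

Let $Z$ be the set of slots of hub vertices, and put
$$I_j=S_j^+\cup T_j^\pm\cup P_j^\pm\cup\bigcup_aY_{j,a}^\pm\cup S_{j+1}^-,\qquad W_j=V(\widehat G)\setminus I_j,\qquad Z_j=S_{j+1}^+\cup S_j^-.$$
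The sets $I_j$ of one group partition the slots outside $Z$, and $Z_j\subseteq W_j$.

An edge of $\Gamma$ is *internal* to $j$ if both its slots lie in $I_j$. It is *private* if it is internal to exactly one batch. Let $\Gamma_j$ consist of the edges private to $j$. These graphs are edge-disjoint.

Define weights $w_j$ on $\Gamma$ as follows. A private edge gives a unit share to the group of its batch. Any other edge gives a share $1/q$ to every group. Each group divides its share equally among those of its batches $j$ for which the edge lies within $W_j$. Thus $\sum_jw_j=1$.

Finally, for an edge $e$ of $G$ or $\widehat G$, put $\omega_j(e)=\tau^{-k}$, where $k$ is the number of its underlying vertices in $S_j$.

**Lemma 7.** *The hub and classes can be chosen so that, in the case of $M_n$, each meets the two levels equally, and the following hold.*

**(P1)** *Every vertex has $(1+o(1))\tau d$ neighbours in each class. Every slot has $\tilde\Omega(d)$ non-private $\Gamma$-edges to $Z$ and to each $Z_j$. Every edge of $G$ is opposite to $O(\tau^2d^2)$ edges of $G[S_j\cup T_j]$.*

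**(P2)** *Let $x,y$ have distance $k\in[1,8]$, and fix a group $g$. Prescribe a direction for each edge of a detour. For each inner vertex, prescribe either the hub or a class of $g$. Then $\Omega(\tau^{k+3}d^2)$ detours from $x$ to $y$ obey these prescriptions in $\Gamma$ and have no edge internal to a batch outside $g$.*

**(P3)** *Let $X=C^+\cup C'^-\subseteq I_j$, where $C,C'$ are classes of the group of $j$. The following functions are negligible:*
$$\deg_{\Gamma_j[X]}-\lambda1_X,\qquad \partial w_j-\bar D1_Z-\tfrac m{m-1}\bar D1_{W_j\setminus Z},\qquad \deg_{\widehat G[W_j]}-(1-\tfrac1{2m})d\,1_{W_j}.$$

**(P4)** *For such an $X$, fix an edge $f$ of $\widehat G[X]$. Consider the pairs consisting of a path $wss'w'$ in $\widehat G$ and a detour from $w$ to $w'$ in $\widehat G[X]$ through $f$. The sum of $\omega_j(ss')$ over these pairs is $O(\tau^6d^4)$.*

*Proof.* From each level of $M_n$, or from $V(O_n)$, move fewer than $2\ell$ *exceptional* vertices to the hub, leaving a multiple of $2\ell$. Partition what is left into bundles of $2\ell$ vertices with pairwise distances greater than 100. This is possible by the Hajnal–Szemerédi theorem, applied to the 100th power of $G$.

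Independently in each bundle, put a random half in the hub. For each group independently, send the other half to the $\ell$ classes by a random bijection. This gives the required sizes.

Within a ball of radius 50, the non-exceptional vertices receive independent labels. Each lies in the hub with probability $1/2$, and in a given class with probability $\tau$. A slot outside $Z$ lies in $I_j$ for one uniformly random batch of each group, independently over the groups.

Each count in (P1), (P2) and (P4) is a sum of terms of size $\tilde O(1)$ over $O(d^h)$ bounded configurations around a fixed root, where $h\in\{1,2,4\}$. Every vertex outside the root lies in $O(d^{h-1})$ of these configurations. For (P4), this holds because the stabilizer of $f$ moves each nearby vertex outside $f$ in an orbit of size at least $n$.

Condition on the labels of the root. By McDiarmid's inequality, we may assume that each count is within $d^{h-1/3}$ of its mean. Exceptional vertices change the mean by $\tilde O(d^{h-1})$. The means are as follows.

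* In (P1), an edge meeting $Z$ is never private. An edge from a slot outside $Z$ ends in $Z_j$ and is internal in two other groups with probability at least $\tau m^{-2}$. The other means are immediate.
* In (P2), Lemma 4 supplies $\Omega(d^2)$ correctly directed detours. Each has the prescribed labels with probability at least $\tau^{k+3}$. Given these labels, it has an edge internal in another group with probability $O(q/m)$.
* In (P4), there are $O(d^4)$ configurations through $f$, each on ten distinct vertices. Six detour vertices outside $f$ must lie in prescribed classes. Independently, $\mathbb E\,\omega_j(ss')\le4$.

The functions in (P3) are balanced, by the class sizes. They have mean zero at slots not adjacent to an exceptional vertex. For the second function this follows from symmetry. Given the labels of $s$, the expectation of $\partial w_j(s)$ is the same for all $j$ with $s\in W_j$. These expectations sum to $r$, and there are $qm$ such batches if $s\in Z$ and $q(m-1)$ otherwise. Hoeffding's inequality and Lemma 2 complete the proof. ∎

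Fix such a choice. By (P1)–(P3), the graphs $\Gamma_j[X]$, $\widehat G[S_j^\pm]$, $\widehat G[Z_j]$ and $\widehat G[W_j]$ are rich. Also, $Z$ and every $Z_j$ are cores of the graph of non-private edges of $\Gamma$.

## 6. Paths containing switches

In Sections 6 and 7 we fix a batch $j$ and abbreviate $S_j,T_j,P_j,Y_{j,a},D_j,\omega_j$ to $S,T,P,Y_a,D,\omega$. Its *colours* are the elements $c\in\mathbb Z_D$.

### 6.1 The structure

Apply Lemma 3 to $\widehat G[S^\pm]$ with $p=\Theta(\tau d)$. Each sparsifier has bounded degree. By Lemma 1 and (5), it is connected within each component of $\widehat G$. So it is a weakly connected digraph on $S$.

By (P3), Lemma 1 and integrality, $\Gamma_j[S^+\cup T^-]$ has a $\lfloor\lambda/2\rfloor$-regular spanning subgraph. It therefore has that many disjoint perfect matchings.

Assign to each colour $c$ one sparsifier $J_c$ and one of these matchings, using each $O(1/\tau)$ times. Write $t\mapsto t^*$ for the matching of the colour under discussion. These edges only guide the construction.

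Call the vertices of $S\cup T$ *centres*. We use three kinds of *pieces*.

* An *end arc* goes from a given $t\in S$ into $P$, or from $P$ to a given $t\in T$.
* For adjacent centres $t,t'$, a *bridge* $[t\Rightarrow t']$ is the directed interior $u,\sigma t,\sigma t',u'$ of a detour from $t$ to $t'$. Its middle edge is its *crossing edge*. The edges $tu$ and $t'u'$ are its *links*; they are not part of the bridge.
* A *hexagon at $t$* is a cycle $v_1\dots v_6$, formed by an edge $v_1v_2$ and one of its detours, with $v_1$ adjacent to $t$.

A *join*, written $\cdots$, is a directed detour between two specified vertices. All arcs of pieces and joins must lie in $\Gamma_j$. All their vertices must lie in $P$, except the centre of an end arc.

For every colour $c$ and every $t\in S$ we build a directed path from $t$ to $t^*$, called the *strand* $(c,t)$. Each arc $tt'$ of $J_c$ has its own hexagon at $t$, which is used in three routes:
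$$\begin{array}{ll}
v_1v_2\cdots v_4v_3&\text{on strand }(c,t),\\
[t'\Rightarrow t]\cdots v_5v_6\cdots[t\Rightarrow t']&\text{on strand }(c,t'),\\
v_2v_3\cdots v_6v_1\cdots v_4v_5&\text{on strand }(c+1,t).
\end{array}\tag{6}$$
These routes prescribe the directions of the six hexagon edges.

Strand $(c,t)$ consists of an end arc from $t$, its routes in any order, a bridge $[t\Rightarrow t^*]$, and an end arc to $t^*$. Consecutive items are connected by joins. Every strand has bounded length.

We also need to control the set of pool vertices used. For each zigzag of $\mathbb Z_K$, form an *order* of classes: first $T$, then the classes $Y_a$ in zigzag order, then $S_{j+1}$. A *stage* is a graph $\Lambda=\Gamma_j[C^+\cup C'^-]$, where $C,C'$ are consecutive in an order. Each order has $K+1$ stages, and no stage belongs to two orders.

For a stage $\Lambda$, let $\nu_s$ be uniform on the neighbours of $s$ in $V(\Lambda)$. Here neighbours are taken in $\Gamma_j$ if $s\in I_j$, and in $\widehat G$ otherwise. In both cases there are $\Theta(\tau d)$ of them. Define $\theta_e$ as in Section 3. For vertices $u$ and edges $uv$ of $G$, put
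$$\mu_u=\nu_{u^+}+\nu_{u^-},\qquad\psi_{uv}=\theta_{u^+v^-}+\theta_{v^+u^-}.$$
Then $\partial\psi_{uv}=\mu_u+\mu_v$.

By (P2), each nondegenerate choice in the definition of $\theta_e$ has probability $O(\tau^{-8}d^{-4})$. Degenerate choices through a given edge $f$ contribute $\tilde O(1/d)$ in total. So (P4) gives
$$\sum_{e\in E(G)}\omega(e)|\psi_e(f)|=O(\tau^{-2})\qquad(f\in E(\Lambda)).\tag{7}$$

**Lemma 8.** *The strands can be chosen as pairwise edge-disjoint paths, with the strands of each colour vertex-disjoint, so that the following holds. The set $V_c$ of pool vertices on strands of colour $c$ has a perfect matching in $G$, and for every stage $\Lambda$,*
$$\Big\|\sum_{u\in V_c}\mu_u\Big\|_\Lambda=o(K/\lambda).\tag{8}$$

The rest of this section proves the lemma.

### 6.2 Random placement

Choose all pieces independently and uniformly among the permitted options. Then choose each join uniformly, using its own independent variable. Leave a join empty if its endpoints coincide; this will be excluded.

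Since $K\tau=\Theta(1/m)$, properties (P1)–(P3) show that a fraction $\Omega(m^{-6})$ of all options for a piece is permitted. The endpoints of a join are within distance 4 of a common centre. So, by (P2), a fraction $\Omega(m^{-11})$ of its detours is permitted.

A *position* is a pool vertex, edge or link of this construction, regarded as a random object. It depends on at most three variables, and each variable affects $O(1)$ positions. Call an edge position *ordinary* if it is not an end arc, crossing edge or link.

Every position other than a crossing edge belongs to a centre, with the two halves of a bridge belonging to its two centres. It lies within distance 16 of that centre.

Put $\kappa=m^{23}$. For a vertex position belonging to $t$, and for an ordinary edge or link belonging to $t$, respectively, we have
$$\Pr(\text{it equals }v)=O(\kappa d^{-\operatorname{dist}(t,v)}),\qquad\Pr(\text{it equals }e)=O(\kappa d^{-1-\operatorname{dist}(t,e)}).\tag{9}$$
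Indeed, a position involves at most two pieces and one join. Its law is therefore at most $O(m^{6+6+11})$ times its law without restrictions on labels and arcs. An unrestricted half-bridge is uniform on $n^2$ of the $n(n+1)$ paths of length two from $t$. All other unrestricted choices respect the stabilizer of $t$. So the law is at most $O(\kappa)$ times a law invariant under that stabilizer. For bounded $\rho$, the stabilizer is transitive on the $\Theta(d^\rho)$ vertices and on the $\Theta(d^{\rho+1})$ edges at distance $\rho$ from $t$. This proves (9).

Similarly, a crossing edge over $tt'$ equals any given edge opposite to $tt'$ with probability $O(\kappa d^{-2})$.

By (P1), there are $O(\tau d^\rho)$ centres at distance $\rho\ge1$ from any vertex. Summing over the centres gives the following bounds.

**(a)** For one colour, the expected number of vertex positions equal to a given $v\in P$ is $O(\kappa\tau)=o(1)$.

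**(b)** For one colour, the expected number of ordinary edges equal to a given $e$ is $O(\kappa\tau/d)$. For links the bound is $O(\kappa/d)$.

**(c)** Over all colours, the expected number of strand edges equal to a given $e$ is $o(1)$.

To see (c), note that ordinary edges contribute $O(\kappa\tau)$ by (b). Crossing edges contribute $O(\tau^2d^2\cdot\tau^{-1}\cdot\kappa d^{-2})=O(\kappa\tau)$ by (P1). End arcs contribute $O(D/(K\lambda))=O(1/q)$.

### 6.3 Bad events

**Collisions.** We forbid equality of two vertex positions that share a colour, and equality of any two strand edges. Each such event involves at most six variables.

For a fixed position, its collisions with positions on disjoint sets of variables have total probability $o(1)$, by (a) and (c). There are $O(1)$ other collisions, and each has probability $\tilde O(1/d)$. This is because the vertices within one piece or join are distinct, and each newly chosen vertex takes any given value with conditional probability $\tilde O(1/d)$. So collisions contribute $o(1)$ to (3).

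**Loads.** The *load positions* of colour $c$ are its ordinary edges and the links of its bridges over $J_c$. These links meet $S$. Fix $c$, a stage $\Lambda$ and $f\in E(\Lambda)$. For a load position $a$, put $\xi_a=|\psi_a(f)|$. By (b) and (7),
$$\sum_a\mathbb E\xi_a\le M\quad\text{for some }M=\Theta(\kappa/\lambda).$$
Lemma 1 gives $\xi_a\le M$.

We control $\sum\xi_a$ through events with few variables, an idea related to [6]. Put $Q=d^{100}$ and $k=\lceil\log d\rceil$. Give each load position an additional independent uniform variable $\zeta_a\in\mathbb Z_Q$. Say that $a$ *covers* the $\lfloor Q\xi_a/M\rfloor$ consecutive residues starting at $\zeta_a$. Only positions whose centres are near $f$ can have $\xi_a\ne0$. We consider only these, and there are fewer than $Q$ of them.

For each residue and each set of $k$ such positions with pairwise disjoint sets of variables, forbid the event that they all cover this residue. Such an event involves at most $4k$ variables. For a fixed residue, the probabilities sum to at most
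$$\frac1{k!}\Big(\sum_a\mathbb E\xi_a/M\Big)^k\le\frac1{k!}.$$
Each variable is relevant to $d^{O(1)}$ choices of $c$, $\Lambda$, $f$ and the residue. So these events contribute $d^{O(1)}16^k/k!=o(1)$ to (3).

We can therefore avoid all the bad events. The strands then have the required disjointness. Each position shares variables with $O(1)$ others, so every residue is covered $O(k)$ times. Averaging over the residues gives
$$\sum_a|\psi_a(f)|=O(\kappa\log d/\lambda)\quad\text{for all }c,\Lambda,f.\tag{10}$$

### 6.4 Proof of (8)

A strand from $t$ lies in a bipartite ball and ends at a neighbour of $t$. Its second, fourth, … edges therefore form a perfect matching of its inner vertices. These are exactly the edges whose heads have even distance from $t$.

Together, these edges give a perfect matching of $V_c$. It consists of ordinary edges and, for each arc $tt'$ of $J_c$, the crossing edge of the second bridge in (6). For that bridge $u,\sigma t,\sigma t',u'$, we have
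$$\mu_{\sigma t}+\mu_{\sigma t'}=\partial\big(\psi_{u\,\sigma t}+\psi_{u'\sigma t'}-\psi_{tu}-\psi_{t'u'}\big)+\mu_t+\mu_{t'}.$$
Hence, by (10), $\sum_{u\in V_c}\mu_u$ differs from $\sum_{tt'\in J_c}(\mu_t+\mu_{t'})$ by a function of $\Lambda$-norm $O(\kappa\log d/\lambda)$.

By (5), there is $z$ on $\widehat G[S^\pm]$ with $\partial z=\deg_{J_c}$ and $\|z\|_\infty=O(1/\lambda)$. Then
$$\sum_{tt'\in J_c}(\mu_t+\mu_{t'})=\partial\sum_{t^+t'^-}z(t^+t'^-)\,\psi_{tt'}.$$
All edges within $S$ have $\omega=\tau^{-2}$, so (7) bounds the $\Lambda$-norm of this function by $O(1/\lambda)$. Since $\kappa\log d=o(K)$, Lemma 8 follows. ∎

## 7. Completing the paths of a batch

**Lemma 9.** *The strands extend to $D$ edge-disjoint perfect matchings of $I_j$ in $\Gamma_j$, one for each colour. As a set of arcs, each matching is a family of paths from $S_j$ to $S_{j+1}$.*

*Proof.* Distribute the colours evenly among the $K$ orders. Each stage then serves $O(D/K)=O(\lambda/q)$ colours.

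**Assigning the unused pool vertices.** In $M_n$, the set $P\setminus V_c$ meets the two levels equally. Pair its vertices arbitrarily across the levels. In $O_n$, treat its vertices singly.

For each colour $c$, assign each pair or single vertex independently to a uniformly random stage of the order of $c$. We may assume that, for each $u\in P$ and each class $C$, at most $2D/K$ colours assign $u$ to a stage starting at $C$, and likewise for stages ending at $C$.

A *task* is a colour $c$ together with a stage $\Lambda$ of its order. Let $U$ be the set of pool vertices assigned to it. It suffices to find, edge-disjointly over all tasks, a perfect matching of $V(\Lambda)\cup U^\pm$ in $\Gamma_j$ with no edge inside $U^\pm$. Such a matching joins one class to the next by paths of length one or two. It cannot use an edge of a strand.

**The remaining demand.** Give each edge from $s\in U^\pm$ to $V(\Lambda)$ its weight under $\nu_s$. The demand left on $V(\Lambda)$ is $h=1_{V(\Lambda)}-\sum_{u\in U}\mu_u$. Write $b\approx b'$ if $\|b-b'\|_\Lambda=o(1/\lambda)$. We may assume that
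$$\sum_{u\in U}\mu_u\approx\frac1{K+1}\sum_{u\in P\setminus V_c}\mu_u\approx\frac1{K+1}\sum_{u\in P}\mu_u\approx\frac K{2(K+1)}1_{V(\Lambda)}.$$

For the first relation, the difference is balanced and has mean zero. By Hoeffding's inequality we may assume it is uniformly $o(1)$, so Lemma 2 applies. The second relation is (8).

For the third, (P3) shows that $\lambda\nu_s=1+\tilde O(d^{-1/3})$ on its support, for each $s\in P^\pm$. Summing (P3) over the $K/2$ pool classes then shows that $\lambda(\sum_{u\in P}\mu_u-\frac K21_{V(\Lambda)})$ is negligible. Now apply Lemma 1.

Likewise $1_{V(\Lambda)}\approx\deg_\Lambda/\lambda$. Therefore
$$h\approx\frac\alpha\lambda\deg_\Lambda,\qquad\alpha=1-\frac K{2(K+1)}\in(\tfrac12,1).$$
Fix an assignment for which this holds for every task.

**A fractional matching with a reserve.** Split each stage $\Lambda$ into $p$ sparsifiers, where $p$ is the power of two in $[\lambda/\sqrt q,\,2\lambda/\sqrt q)$. Give each colour $c$ using $\Lambda$ its own sparsifier $H_c$. Let $\Lambda'$ be the union of the unassigned sparsifiers. It contains a fraction $1-O(q^{-1/2})$ of every cut of $\Lambda$. By (1) and (5),
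$$\Big\|h-\frac p{10\lambda}\deg_{H_c}-\frac\alpha\lambda\deg_{\Lambda'}\Big\|_{\Lambda'}\le\frac{1/5+o(1)}\lambda.$$
So the task has a fractional perfect matching $x$ with weight $p/(10\lambda)$ on $H_c$. Its other weights lie in $[0,2/\lambda]$ and are supported on $\Lambda'$ and the edges at $U^\pm$. Call these other edges *shared*.

**Separating the tasks.** Put $\Delta=\sqrt q$. Each shared edge $e$ occurs in $O(\lambda/q)$ tasks, so the numbers $\Delta x(e)$ sum to less than 1 over the tasks. Independently, give each shared edge to at most one task, with these probabilities. In that task, give it weight $1/\Delta$.

By Chernoff's inequality, the weight of a task at a given slot changes by more than $\Delta^{-1/4}$ with probability at most $2e^{-\sqrt\Delta/3}=d^{-\omega(1)}$. We may assume this never happens.

At each $s\in U^\pm$, rescale the weights to sum to 1. In the excluded case that $s$ received no edge, use its original weights. By symmetry among the edges at $s$, every edge still has expected weight $x(e)$.

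The degree error $b$ is thus supported on $V(\Lambda)$, balanced, and of mean zero. Outside the excluded events it is uniformly $o(1)$. By Lemma 2, we may assume $\|b\|_\Lambda=o(1/\lambda)$. By (5), $\|b\|_{H_c}=o(p/\lambda)$.

We can therefore correct the error on $H_c$ while keeping all weights nonnegative. The tasks now have fractional perfect matchings with disjoint supports. Integrality finishes the proof. ∎

## 8. Proof of Theorem 1

### An exact 2-factorization

Let $A_j\subseteq\Gamma_j$ be the union of the matchings from Lemma 9. It is $D_j$-regular on $I_j$. Put
$$H=\Gamma-\bigcup_jA_j,\qquad x_j=w_j|_{E(H)},\qquad f_j=D_j1_{W_j}.$$
Then $\sum x_j=1$ on $E(H)$ and $\sum f_j=\deg_H$.

An edge of $A_k$ has $w_j$-weight $1/(m-1)$ if $j$ is another batch in the group of $k$, and weight zero otherwise. Thus
$$\partial x_j=\partial w_j-\frac1{m-1}\sum_kD_k1_{I_k},$$
where $k$ runs over the other batches in the group of $j$.

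By (P3), $f_j-\partial x_j$ is a negligible function plus bounded multiples of $1_Z$ and of these $m-1$ functions $1_{I_k}$. These indicators are negligible as well. Indeed, (P3) gives $\|1_X\|\le2/\lambda$ for the sets $X$ considered there, and each $I_k$ is a disjoint union of $\tilde O(1)$ such sets. Moreover, $1_Z$ is the constant function $1=\partial(1/d)$ minus the indicators $1_{I_k}$ of one group.

All non-private edges lie in $H$, and those within $W_j$ have $x_j\ge1/(qm)$. So Lemma 5 splits $H$ into graphs $H_j$, where $H_j$ is $D_j$-regular on $W_j$ and has core $Z_j$. Lemma 6 splits $H_j$ into $D_j$ perfect matchings without directed cycles.

Give one of these matchings to each colour $c$ of batch $j$, and add the matching of that colour from Lemma 9. The result is a 2-factor $F_c$. The $r$ factors obtained in this way partition the edges of $\Gamma$.

Each $F_c$ consists of paths from $S_j$ to $S_{j+1}$ and paths from $S_{j+1}$ back to $S_j$. Hence every cycle of $F_c$ contains a strand.

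### Merging the cycles

Consider the hexagon of an arc $tt'$ of $J_c$. Its edges $v_1v_2$, $v_3v_4$, $v_5v_6$ have colour $c$, and the other three have colour $c+1$. To *switch* it, exchange these two colours on its edges. We now ignore directions.

In colour $c+1$, the switch makes the replacement
$$v_2v_3\cdots v_6v_1\cdots v_4v_5\quad\longrightarrow\quad v_2v_1\cdots v_4v_3\cdots v_6v_5.$$
These two paths have the same ends and the same vertices. So the vertex sets of the cycles of colour $c+1$ do not change.

In colour $c$, it makes the replacement
$$\{\,v_1v_2\cdots v_4v_3,\ \ v_5v_6\,\}\quad\longrightarrow\quad\{\,v_3v_2\cdots v_4v_5,\ \ v_6v_1\,\}.$$
If the two old paths lie on different cycles, these cycles merge into one.

Within each colour, the subpaths involved in different switches are vertex-disjoint. So the switches do not interfere with one another.

Form an auxiliary graph on the cycles of $F_c$, in which each arc $tt'$ of $J_c$ joins the cycles through $t$ and $t'$. It is connected, because $J_c$ is weakly connected and every cycle meets $S_j$. Choose a spanning tree and switch its hexagons. Doing this for every colour turns all $r$ factors into Hamilton cycles. Together with the matching deleted in Lemma 4 when $d$ is odd, they decompose $G$. ∎

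## 9. Proof of Theorem 2

### Upper bound

Orienting the cycles of a 2-factor gives a perfect matching of $\widehat G$. By Brégman's theorem, there are at most $(d!)^{N/d}=((1+o(1))d/e)^N$ of these.

### Lower bound

Fix one colour of one batch $j$, with its matching from Lemma 9. Write $W_j=Z_j\cup U^\pm$.

Every perfect matching of $\widehat G[W_j]$ without directed cycles completes this colour to a 2-factor in which each cycle contains a strand. The switches of Section 8 turn that factor into a Hamilton cycle. They alter only edges within $P_j$, so the matching can be recovered from the Hamilton cycle. It therefore suffices to count these acyclic matchings.

Put $d'=(1-\frac1{2m})d$. By (P3) and Lemma 1, there are weights $x=1+o(1)$ on the edges of $\widehat G[W_j]$ with $\partial x=d'1_{W_j}$.

Let $L$ be a sufficiently large fixed power of $\lceil\log d\rceil$. Label the vertices of $U$ independently and uniformly from $\{1,\dots,L\}$. On an arc within $U$, put $y=Lx$ if the label increases by exactly one along it, and $y=0$ otherwise.

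For $s\in U^\pm$, let $y_U(s)$ be the total weight of these arcs at $s$. Let $a(s)=\Theta(\tau d)$ be the total $x$-weight from $s$ to $Z_j$. On the edges from $s$ to $Z_j$, put
$$y=x\cdot\frac{d'-y_U(s)}{a(s)}.$$
Inside $Z_j$, put $y=x$. By Hoeffding's inequality we may assume $y_U(s)\le d'$ for all $s$. Then $0\le y\le(1+o(1))L$, and the support of $y$ has no directed cycle.

The error $d'1_{W_j}-\partial y$ is supported on $Z_j$. Every edge satisfies $|\mathbb Ey-x|=O(1/(L\tau))$. As in Lemma 6, we may assume that $\partial(y-\mathbb Ey)$ is negligible. So the error has norm $O(1/(L\tau))$.

The loss in Lemma 1 for $\widehat G[Z_j]$ does not depend on $L$. For our choice of $L$, we can thus remove the error by changing the weights inside $Z_j$ by at most $1/2$.

Now $y/d'$ is a doubly stochastic matrix of order $N'=|U|+|S_j|$, with entries at most $(1+o(1))L/d$. By the Egorychev–Falikman theorem, its permanent is at least $N'!/N'^{N'}\ge e^{-N'}$. Its support therefore contains at least $((1-o(1))d/(eL))^{N'}$ perfect matchings, all acyclic.

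By the local lemma, this conclusion holds for at least $e^{-o(N)}L^{|U|}$ labellings. A given matching consists of $|S_j|$ paths, and the first label on each path determines the others. So it arises from at most $L^{|S_j|}$ labellings. The number of acyclic matchings is consequently at least
$$e^{-o(N)}L^{-2|S_j|}\big((1-o(1))d/e\big)^{N'}.$$
Finally, $|S_j|\le\tau N$ and $N-N'\le N/m$, while $\tau\log L\to0$ and $(\log d)/m\to0$. The lower bound is therefore $((1-o(1))d/e)^N$. ∎

## References

1. N. Biggs, Some odd graph theory, *Ann. New York Acad. Sci.* 319 (1979), 71–81.
2. D. Bradač and O. Janzer, Hamiltonicity of regular sublinear expanders, arXiv:2605.15043 (2026).
3. D. Duffus, H. Kierstead and H. Snevily, An explicit 1-factorization in the middle of the Boolean lattice, *J. Combin. Theory Ser. A* 65 (1994), 334–342.
4. A. Ferber, E. Long and B. Sudakov, Counting Hamilton decompositions of oriented graphs, *Int. Math. Res. Not.* (2018).
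5. P. Gregor, T. Mütze and J. Nummenpalo, A short proof of the middle levels theorem, *Discrete Analysis* 2018:8.
6. D. Harris and A. Srinivasan, The Moser–Tardos framework with partial resampling, *J. ACM* 66 (2019).
7. A. Marcus, D. Spielman and N. Srivastava, Interlacing families II: Mixed characteristic polynomials and the Kadison–Singer problem, *Ann. of Math.* 182 (2015), 327–350.
8. G. Meredith and E. Lloyd, The footballers of Croam, *J. Combin. Theory Ser. B* 15 (1973), 161–166.
9. T. Mütze, Proof of the middle levels conjecture, *Proc. Lond. Math. Soc.* 112 (2016), 677–713.
10. T. Mütze, J. Nummenpalo and B. Walczak, Sparse Kneser graphs are Hamiltonian, *J. Lond. Math. Soc.* 103 (2021); arXiv:1711.01636.
11. T. Mütze and F. Weber, Construction of 2-factors in the middle layer of the discrete cube, arXiv:1111.2413 (2011).
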